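\documentclass{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Ram}{\mathcal{R}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Et}{\widetilde{E}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\title[Ramification in prime degree]{Thin Severi--Brauer varieties and
ramification in prime degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Albert asked whether every division algebra of prime degree $p$ is
cyclic. Saltman conjectured that its ramification, at least, is split by
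a cyclic extension of degree $p$; this was known in dimension two. We
prove the conjecture, for all valuations of residue characteristic
different from $p$, over every field containing the $p$-th roots of
unity. In fact a single symbol algebra is isomorphic to the given algebra
at all those valuations where the latter ramifies. Over an arbitrary
field the ramification is split by a radical extension of degree $p$, so
that Albert's criterion for cyclicity is always met up to an unramified
class. The proof uses a pair of thin Severi--Brauer varieties and an
approximation theorem for the valuations of a division algebra.
\end{abstract}
\maketitle

\section{Introduction}

In the language of Knus and Tignol \cite{KT}, a maximal separable subfield
of a central division algebra $A$ of degree $n$ is a thin Severi--Brauer
variety inside the Severi--Brauer variety of $A$: a set of $n$ points in
general position, stable under the absolute Galois group of the centre
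$F$. Albert's cyclicity problem \cite[Problem~1.1]{ABGV} asks whether, for
$n=p$ prime, the points can always be chosen so that the Galois group
permutes them cyclically. By Albert's criterion \cite[Ch.~XI, \S4]{Albert},
it is equivalent to ask whether $A$ is split by a radical extension
$F(\sqrt[p]{a})$. The answer is yes for $p=2$, for $p=3$ \cite{Wed}, and,
by recent work of Belmans and Van den Bergh \cite{BV}, for $p=5$. It is
unknown for $p\geq7$.

Over a number field, cyclicity is proved in two steps. One finds a cyclic
extension that splits the ramification, and one concludes by the Hasse
principle. The second step fails over general fields. Saltman
\cite{SalAbs} conjectured that the first does not: every division algebra
of prime degree $p$ should have all its ramification, suitably defined,
split by a cyclic extension of degree $p$. The two-dimensional case is the
subject of his papers \cite{Sal07,Sal08}; see also Brussel \cite{Brussel}
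and Hu \cite{Hu}. In higher dimension, Pirutka \cite{Pirutka} and Antieau,
Auel, Ingalls, Krashen and Lieblich \cite{AAIKL} split the ramification of
arbitrary Brauer classes, but they adjoin a number of roots that grows
with the dimension.

Our first aim is to show that one root suffices for an algebra of degree
$p$, over any field (Theorem~\ref{thm:radical}): \emph{there is an element
$a\in F^\times$ such that $A$ becomes unramified over $F(\sqrt[p]{a})$ at
every valuation of residue characteristic different from $p$.} If $F$
contains a primitive $p$-th root of unity $\zeta$, the extension is cyclic,
and this is Saltman's conjecture for these valuations. Our second aim is a
sharper statement in that case (Theorem~\ref{thm:symbol}): \emph{there is
a symbol algebra $(a,b)_\zeta$ over $F$ that is isomorphic to $A$ over the
henselization at every such valuation where $A$ ramifies.} Thus no
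comparison of the maximal subfields at these valuations can show that an
algebra of prime degree is not cyclic. Amitsur's noncrossed products
\cite{Amitsur} show how different the situation is when the degree has a
square factor.

We do not solve Albert's problem: the unramified class that remains over
$F(\sqrt[p]{a})$ is not shown to vanish. Nor do we treat valuations of
residue characteristic $p$, and without roots of unity we obtain a radical
extension rather than a cyclic one.

Section~\ref{sec:val} contains the facts we need on valued algebras. In
Section~\ref{sec:thin} we pass to the field $E$ over which a thin
subvariety becomes an affine line over $\Fp$, and we construct over $E$ a
second thin subvariety, complementary to the first. In
Section~\ref{sec:approx} we show that elements defined over $E$ can be
approximated by elements of $A$ at all the ramified valuations at once.
The main theorems are proved in Section~\ref{sec:split}, where we also show
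that the first one holds in degree $n$ exactly when $n$ is squarefree.

Pairs of generators like those of Section~\ref{sec:thin}, and the idea of
combining elements of the two subfields they generate, go back to Rowen
and Saltman \cite{RS82,RS96}. Section~\ref{sec:approx} is modelled on the
approximation theorems for compact sets of dependent valuations, for which
see Anscombe, Dittmann and Fehm \cite{ADF}. There, bounded functions are
made from a polynomial without residual roots. Our residue fields may be
algebraically closed, and we use the reduced norm instead.

\section{Valued algebras of prime degree}
\label{sec:val}

\subsection{Ramified valuations}
We fix a prime $p$, a field $F$ of characteristic different from $p$, and
a central division $F$-algebra $A$ of degree $p$. We write
$A_K=A\otimes_FK$ for an extension $K/F$.

Valuations may have any rank, and two valuations with the same ring are
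identified. A valuation is a \emph{coarsening} of $v$ if its ring contains
that of $v$. We write $F_v$ for the henselization at $v$ and $A_v$ for
$A_{F_v}$. A central simple algebra is \emph{unramified} at $v$ if its
class over $F_v$ comes from the Brauer group of the valuation ring of
$F_v$, and \emph{ramified} otherwise. Unramified algebras stay unramified
under extensions of valued fields. For a discrete valuation with $v(p)=0$,
the algebra $A$ is unramified exactly when its residue vanishes.

We use the following known results, in which a bar denotes the residue ring.
\begin{enumerate}
\item[(V1)] The valuation $v$ extends to $A$ if and only if $A_v$ is a
division algebra. The extension is then unique, given by
$v(z)=\frac1p v(\Nrd z)$, and $A$ and $A_v$ have the same value group and
residue ring \cite[Theorem~2]{Morandi}. The roots of the reduced
characteristic polynomial of $z$ all have value $v(z)$. Hence
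$v(\Trd z)\geq v(z)$, and $v(\Nrd(1+z)-1)>0$ if $v(z)>0$.
\item[(V2)] Suppose $v$ extends to $A$ and $v(p)=0$. Then
\[
[\overline A:\overline F]\cdot\bigl(v(A^\times):v(F^\times)\bigr)=p^2
\]
\cite{Draxl}. The centre of $\overline A$ is Galois over $\overline F$, with
group a quotient of $v(A^\times)/v(F^\times)$, and $A$ is unramified at $v$
if and only if $v(A^\times)=v(F^\times)$ \cite[\S\S1--2]{JW}.
\end{enumerate}
Let
\[
\Ram(A)=\{\,v\mid v(p)=0\text{ and $A$ is ramified at $v$}\,\}.
\]
By (V1) and (V2), a valuation with $v(p)=0$ lies in $\Ram(A)$ if and only
if it extends to $A$ with $v(A^\times)\neq v(F^\times)$, or equivalently if
it extends to $A$ with $\overline A$ commutative. In that case
$\overline A$ is either $\overline F$ or a cyclic extension of
$\overline F$ of degree $p$.

The valuation rings of $F$ form a closed subset of the compact space
$\{0,1\}^F$. In the induced topology, an inequality $v(f)>v(g)$ or
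$v(f)\geq v(g)$ with $f,g\in F$ defines an open and closed set.

\begin{lem}\label{lem:compact}
The set $\Ram(A)$ is compact. Every $v\in\Ram(A)$ has a coarsest
coarsening $v^\sharp$ in $\Ram(A)$.
\end{lem}

\begin{proof}
The set $\Ram(A)$ is defined by $v(p)=0$ and by the following closed
conditions, for all $y,z\in A$:
\[
v(\Nrd(1+z))\geq\min\{0,v(\Nrd z)\},
\]
\[
v(\Nrd y)\geq0\text{ and }v(\Nrd z)\geq0\ \Longrightarrow\
v(\Nrd(yz-zy))>0.
\]
The rings of the coarsenings of $v$ that lie in $\Ram(A)$ form a chain.
Their union lies in the closure of this chain, hence in $\Ram(A)$.
\end{proof}

\begin{lem}\label{lem:primetop}
Let $K/F$ be a finite extension of degree prime to $p$. Every valuation in
$\Ram(A_K)$ restricts to a valuation in $\Ram(A)$. If $K/F$ is Galois,
every extension to $K$ of a valuation in $\Ram(A)$ lies in $\Ram(A_K)$.
\end{lem}

\begin{proof}
The first claim holds because unramified algebras stay unramified. For the
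second, let $u$ extend $v\in\Ram(A)$. The degree $[K_u:F_v]$ is prime to
$p$, so $A_v\otimes_{F_v}K_u$ is a division algebra. The group
$u(K^\times)/v(F^\times)$ has order prime to $p$, so it does not contain
the nontrivial $p$-group $v(A^\times)/v(F^\times)$.
\end{proof}

\subsection{Almost central elements}
In this subsection $v$ is a valuation of $A$ with $v(p)=0$. For
$y,z\in A^\times$ we write $y\approx z$ if $v(y-z)>v(z)$. This is an
equivalence relation, compatible with products.

We call $z\in A^\times$ \emph{almost central} if $z\approx c$ for some
$c\in F^\times$. By (V1) we then have $c\approx\frac1p\Trd z$. Thus $z$ is
almost central if and only if $\Trd z\neq0$ and $z\approx\frac1p\Trd z$. In
particular
\begin{equation}\label{eq:tracezero}
v(1+t)=\min\{0,v(t)\}\qquad\text{for all $t\in A$ with $\Trd t=0$},
\end{equation}
since otherwise $t\approx-1$.

We call $z$ \emph{almost radical} if $z^p$ is almost central and $z$ is
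not. This property depends only on the class of $z$ under $\approx$. By the
trace criterion, it is the same whether $z$ is viewed in $A$ or in $A_K$,
for any valuation of $A_K$ extending $v$.

\begin{lem}\label{lem:radical}
Let $z$ be almost radical and $a=\frac1p\Trd(z^p)$. There is $z_1\in A_v$
with $z_1\approx z$ and $z_1^p=a$. Hence $F_v[T]/(T^p-a)$ is isomorphic to a
maximal subfield of $A_v$.
\end{lem}

\begin{proof}
The field $F_v(z)$ is henselian and $z^pa^{-1}\approx1$, so $z^pa^{-1}=r^p$
for some $r\approx1$ in $F_v(z)$. Put $z_1=zr^{-1}$. This element is not
central, because $z$ is not almost central, so it has degree $p$ over $F_v$.
\end{proof}

If $\zeta\in F$ is a primitive $p$-th root of unity, $(a,b)_\zeta$ denotes
the algebra generated by $x,y$ with $x^p=a$, $y^p=b$ and $xy=\zeta yx$.

\begin{lem}\label{lem:pair}
Suppose $\zeta\in F$, and let $x,y\in A^\times$ satisfy
$xy\approx\zeta yx$.
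\begin{enumerate}
\item[(a)] For all $c_{ij}\in F$ $(0\leq i,j<p)$ we have
\[
v\Bigl(\sum c_{ij}x^iy^j\Bigr)=\min v(c_{ij}x^iy^j).
\]
In particular the elements $x^iy^j$ form a basis of $A$.
\item[(b)] The elements $x$ and $y$ are almost radical, and
$A_v\simeq(a,b)_\zeta\otimes F_v$ with $a=\frac1p\Trd(x^p)$ and
$b=\frac1p\Trd(y^p)$.
\end{enumerate}
\end{lem}

\begin{proof}
Define $F$-linear maps $\pi_{ij}\colon A\to A$ by
\[
\pi_{ij}(z)=\frac1{p^2}\sum_{k,l=0}^{p-1}\zeta^{li-kj}\,
x^ky^l\,z\,y^{-l}x^{-k}.
\]
They do not decrease values. Conjugation by $x^ky^l$ sends $x^iy^j$ to an
element equivalent to $\zeta^{kj-li}x^iy^j$. Therefore
$\pi_{ij}(x^iy^j)\approx x^iy^j$, and $\pi_{ij}$ strictly increases the
value of every other monomial. If $c_{ij}x^iy^j$ is a term of least value
in a sum $z$ as in (a), then $\pi_{ij}(z)\approx c_{ij}x^iy^j$. Hence
$v(z)\leq v(c_{ij}x^iy^j)$, which proves (a).

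Let $z=x^p$ or $z=y^p$. The conjugates of $z$ by $x$ and $y$ are equivalent
to $z$, so $\pi_{00}(z)\approx z$. On the other hand, by (a), $\pi_{00}(z)$
differs from the constant term of $z$ by an element of value greater than
$v(z)$. So $z$ is almost central. The elements $x,y$ are not almost central
since $\zeta\not\approx1$.

By Lemma~\ref{lem:radical} there is $x_1\approx x$ in $A_v$ with $x_1^p=a$.
The element
\[
y_1=\frac1p\sum_{k=0}^{p-1}\zeta^{-k}x_1^kyx_1^{-k}
\]
satisfies $y_1\approx y$ and $x_1y_1=\zeta y_1x_1$. By (a), $x_1$ and $y_1$
generate $A_v$, so $y_1^p\in F_v$. As $y_1^p\approx b$, the element
$y_1^pb^{-1}$ is a $p$-th power in $F_v$, and (b) follows.
\end{proof}

\section{Thin subvarieties with $p$ points}
\label{sec:thin}

\subsection{Affine structures}
Let $F_s$ be a separable closure of $F$, let $\Gamma=\Gal(F_s/F)$, and put
$A_s=A_{F_s}$. Choose a maximal subfield $L\subset A$ and put
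$L_s=L\otimes_FF_s$. The corresponding thin Severi--Brauer variety is the
$\Gamma$-set $X=\Hom_{F\text{-alg}}(L,F_s)$ \cite[\S2]{KT}.

The image $G$ of $\Gamma$ in the symmetric group $\Sym(X)$ is transitive,
so it contains a subgroup $C$ of order $p$, which is a Sylow subgroup. Let
$\Gamma_E\subset\Gamma$ be the subgroup of elements that normalize $C$, and
let $E$ be its fixed field. Over $E$ the set $X$ is thus an affine line
over $\Fp$, with $C$ as its group of translations. The degree $[E:F]$ is
prime to $p$, so $A_E$ is a division algebra. The field $E$ is fixed for
the rest of the paper.

\subsection{A complementary subvariety}
Fix a primitive $p$-th root of unity $\zeta\in F_s$.

\begin{prop}\label{prop:pair}
There are $x,y\in A_s^\times$ such that $L_s=F_s[x]$, $xy=\zeta yx$, and
each of the two subgroups of order $p$ of $A_s^\times/F_s^\times$ generated
by $x$ and by $y$ is stable under $\Gamma_E$.
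\end{prop}

\begin{proof}
Let $T=L_s^\times/F_s^\times$ and let $N$ be its normalizer in
$A_s^\times/F_s^\times$. There is a $\Gamma$-equivariant exact sequence
\[
1\to T\to N\to\Sym(X)\to1.
\]
Let $S$ be the set of homomorphisms $C\to N$ that lift the inclusion of
$C$. Permutation matrices show that $S$ is not empty. It is a principal
homogeneous $\Gamma_E$-set under the abelian group $Z$ of crossed
homomorphisms $C\to T$, so it has a class in $H^1(\Gamma_E,Z)$. We show
that this class vanishes.

Let $E_1$ be the fixed field of the subgroup of $\Gamma_E$ that centralizes
$C$. Its degree over $E$ divides $p-1$. A generator $c$ of $C$ defines an
automorphism of the field $L\otimes_FE_1$. By the Skolem--Noether theorem,
this automorphism is induced by an element of $A_{E_1}^\times$. The $p$-th
power of that element is a scalar, since it is a monomial matrix whose
underlying permutation is a $p$-cycle. Thus $S$ has a point over $E_1$.

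Next let $E_2$ be a compositum of $E$ and $L$, so $[E_2:E]=p$. Then
$A_{E_2}=\End_{E_2}V$, and $V$ is free of rank one over $L\otimes_FE_2$.
After identifying $V$ with $L\otimes_FE_2$, the action of $C$ on $L_s$ by
algebra automorphisms is a point of $S$ over $E_2$.

By restriction and corestriction, the class of $S$ is killed by $p-1$ and
by $p$. Hence $\Gamma_E$ fixes some $s\in S$. Let $y$ represent $s(c)$. The
subgroup $T^C$ of $T$ has order $p$ and is stable under $\Gamma_E$. It has
a generator represented by an element $x$ with $yxy^{-1}=\zeta^{-1}x$. This
element has $p$ distinct eigenvalues, so it generates $L_s$.
\end{proof}

The group $\Gamma_E$ acts by diagonal matrices on the subgroup
$\Pi\simeq\Fp^2$ of $A_s^\times/F_s^\times$ generated by $x$ and $y$. Let
$\Et$ be the fixed field of the kernel of this action. It is Galois over
$E$, of degree dividing $(p-1)^2$. By Hilbert's Theorem~90 we may scale $x$
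and $y$ so that they lie in $A_{\Et}$. Then $\zeta$, $x^p$ and $y^p$ lie in
$\Et$.

The algebra $F_s[y]$ is stable under $\Gamma_E$, so it comes from a maximal
subfield $L'\subset A_E$. This is the second thin subvariety. The elements
of reduced trace zero in $L$ are $\Et$-linear combinations of
$x,\dots,x^{p-1}$, and those in $L'$ are combinations of $y,\dots,y^{p-1}$.

Every $u\in\Ram(A_E)$ extends to a valuation in $\Ram(A_{\Et})$, by
Lemma~\ref{lem:primetop}. We denote such an extension again by $u$.
Lemma~\ref{lem:pair}(a) shows that the value group of $A_{\Et}$ is
generated by $u(\Et^\times)$, $u(x)$ and $u(y)$. Consequently
\begin{equation}\label{eq:notboth}
\text{$u(x)$ and $u(y)$ do not both lie in $u(\Et^\times)$.}
\end{equation}

\begin{prop}\label{prop:product}
Let $\ell\in L$ and $\ell'\in L'$ be nonzero elements of reduced trace
zero. Then $\ell\ell'\in A_E$ is almost radical at every $u\in\Ram(A_E)$.
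\end{prop}

\begin{proof}
We work in $A_{\Et}$. Suppose $u(y)\notin u(\Et^\times)$. The nonzero terms
of $\ell'=\sum_{j=1}^{p-1}d_jy^j$ then have distinct values, so
$\ell'\approx d_jy^j$ for some $j$, and $\ell\ell'\approx d_j\ell y^j$. The
element $\ell y^j$ has reduced trace zero, so it is not almost central. Its
$p$-th power is
\[
(\ell y^j)^p=N_{\Et[x]/\Et}(\ell)\cdot y^{jp}\in\Et^\times.
\]
Hence $\ell\ell'$ is almost radical.

By \eqref{eq:notboth}, the remaining case is $u(x)\notin u(\Et^\times)$.
Then $\ell\approx c_ix^i$ with $0<i<p$ and $c_i\in\Et^\times$, and the same
argument applies to $x^i\ell'$.
\end{proof}

\section{Approximation along the ramified valuations}
\label{sec:approx}

\subsection{Extension of valuations to $A_E$}
For a valuation $v$ of $F$, choose an extension to $F_s$ and let
$G_v\subset G$ be the image of its decomposition group.

\begin{lem}\label{lem:unique}
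A valuation $v$ of $F$ has at most one extension to $A_E$.
\end{lem}

\begin{proof}
By Sylow's theorem, $\Gamma/\Gamma_E$ is the set of subgroups of order $p$
of $G$. The extensions of $v$ to $E$ correspond to the $G_v$-orbits on this
set. Let $u$ correspond to the orbit of $C'$. If $u$ extends to $A_E$, then
$L\otimes_FE_u$ is a field by (V1). So the normalizer of $C'$ in $G_v$ is
transitive on $X$, and it contains a subgroup of order $p$. This subgroup
is $C'$, because $p^2$ does not divide $|G|$. Hence $C'\subset G_v$. The
subgroups of order $p$ of $G_v$ form a single orbit, again by Sylow's
theorem. Thus $u$ is unique, and so is its extension to $A_E$, by (V1).
\end{proof}

\begin{prop}\label{prop:bijection}
Restriction is a bijection $\Ram(A_E)\to\Ram(A)$. If $u$ corresponds to
$v$, then $E_u=F_v$, and every element of $A_E^\times$ is equivalent at $u$
to an element of $A^\times$.
\end{prop}

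\begin{proof}
Let $v\in\Ram(A)$. We claim that $G_v$ has a normal subgroup of order $p$.
The algebra $L_v=L\otimes_FF_v$ is a subfield of $A_v$. Since $v(p)=0$, it
is either unramified or totally ramified over $F_v$. In the first case its
residue field must be $\overline A$, which is cyclic over $\overline F$, so
$L_v/F_v$ is cyclic. In the second case $L_v=F_v(\sqrt[p]{f})$ for some
$f\in F_v$, and its Galois closure $L_v(\zeta)$ has degree $p$ over
$F_v(\zeta)$. The claim follows in both cases.

After changing the extension of $v$ to $F_s$, we may assume that this
normal subgroup is $C$. Then $E\subset F_v$. The induced valuation $u$ of
$E$ has $E_u=F_v$, so it lies in $\Ram(A_E)$. Lemmas~\ref{lem:primetop} and
\ref{lem:unique} now give the bijection. The last assertion holds because
$A\subset A_E\subset A_v$, and $A$ and $A_v$ have the same value group and
residue ring.
\end{proof}

\subsection{The approximation theorem}
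The last assertion of Proposition~\ref{prop:bijection} holds uniformly.

\begin{thm}\label{thm:approx}
For every $z\in A_E^\times$ there is $z'\in A^\times$ such that
$z'\approx z$ at every $u\in\Ram(A_E)$.
\end{thm}

The proof uses cut-off functions, which the next lemma provides.

\begin{lem}\label{lem:cutoff}
Let $u\in\Ram(A_E)$, and let $\delta\in A_E$ satisfy $u^\sharp(\delta)>0$.
There is $\lambda\in F$ such that $u(\lambda-1)>0$ and
\[
w(\lambda)\geq0,\qquad w(\lambda\delta)>0
\qquad\text{for all $w\in\Ram(A_E)$.}
\]
\end{lem}

\begin{proof}
Let $\Lambda$ be the set of $\lambda\in F$ with $u(\lambda-1)>0$ and with
nonnegative value at all the valuations in $\Ram(A_E)$. It is closed under
products. It is enough to find, for each single $w\in\Ram(A_E)$, an element
$\lambda_w\in\Lambda$ with $w(\lambda_w\delta)>0$. Indeed, this inequality
persists in a neighbourhood of $w$. Finitely many such neighbourhoods cover
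$\Ram(A_E)$ by Lemma~\ref{lem:compact}, and the product of the
corresponding elements $\lambda_w$ has the required properties.

If $w(\delta)>0$ we take $\lambda_w=1$. Suppose $w(\delta)\leq0$, and let
$\rho$ be the finest common coarsening of the restrictions of $u$ and $w$
to $F$. The valuations $u$ and $w$ of $A_E$ both have a coarsening that
extends $\rho$. By Lemma~\ref{lem:unique} these two coarsenings coincide,
and we denote them again by $\rho$. From $u(\delta)>0\geq w(\delta)$ we get
$\rho(\delta)=0$.

If $A$ were ramified at $\rho$, then $\rho$ would lie in $\Ram(A_E)$, by
Proposition~\ref{prop:bijection} and Lemma~\ref{lem:unique}. Then
$u^\sharp$ would be a coarsening of $\rho$, and $u^\sharp(\delta)>0$ would
give $\rho(\delta)>0$. So $A$ is unramified at $\rho$.

This has two consequences. First, $\rho(A^\times)=\rho(F^\times)$, so there
is $t\in A$ with $\Trd t=0$ and $\rho(t)=0$. Second, on $F$ the valuation
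$\rho$ differs from both $u$ and $w$. These therefore induce nontrivial
independent valuations on the residue field of $(F,\rho)$. The values
$u(t)$, $w(t)$ and $w(\delta)$ lie in the divisible hulls of the respective
value groups of these induced valuations, because
$\rho(t)=\rho(\delta)=0$. By the approximation theorem for independent
valuations \cite[Theorem~2.4.1]{EP}, there is $f\in F$ with $\rho(f)=0$ and
\[
u(ft)>0,\qquad w(ft)<w(\delta)\leq0.
\]
Put $\lambda_w=\Nrd(1+ft)^{-1}$. By \eqref{eq:tracezero},
\[
w'(\lambda_w)=-p\min\{0,w'(ft)\}\geq0
\qquad\text{for all $w'\in\Ram(A_E)$,}
\]
and $u(\lambda_w-1)>0$ by (V1). So $\lambda_w\in\Lambda$. Finally,
$w(\lambda_w)=-p\,w(ft)>-w(\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
We may assume that $\Ram(A_E)$ is not empty. For each $u\in\Ram(A_E)$,
Proposition~\ref{prop:bijection} applied to $u^\sharp$ gives $z_u\in A$
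such that $\delta_u=z_uz^{-1}-1$ satisfies $u^\sharp(\delta_u)>0$. Let
$\lambda_u$ be given by Lemma~\ref{lem:cutoff}. The open sets
$\{w\mid w(\lambda_u-1)>0\}$ cover $\Ram(A_E)$. Choose a finite subcover,
indexed by $1,\dots,n$, and put
\[
\mu_i=\lambda_i\prod_{k<i}(1-\lambda_k),\qquad
z'=\sum_{i=1}^n\mu_iz_i\in A.
\]
Then
\[
z'z^{-1}-1=-\prod_{i=1}^n(1-\lambda_i)+\sum_{i=1}^n\mu_i\delta_i.
\]
The product and each term of the sum have positive value at every
$w\in\Ram(A_E)$.
\end{proof}

\section{Splitting the ramification}
\label{sec:split}

\subsection{Radical extensions}
If $\Ram(A)$ is empty there is no ramification to split, so we exclude
this case.

\begin{thm}\label{thm:radical}
Let $A$ be a central division algebra of prime degree $p$ over a field $F$,
with $\Ram(A)\neq\emptyset$. There is an extension $K=F(\sqrt[p]{a})$ of
degree $p$ with the following properties.
\begin{enumerate}
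\item[(a)] For every $v\in\Ram(A)$, the algebra $K\otimes_FF_v$ is
isomorphic to a maximal subfield of $A_v$.
\item[(b)] The algebra $A_K$ is unramified at every valuation of $K$ of
residue characteristic different from $p$.
\end{enumerate}
If $F$ contains a primitive $p$-th root of unity, then $K/F$ is cyclic.
\end{thm}

\begin{proof}
Take $\ell,\ell'$ as in Proposition~\ref{prop:product}. By
Theorem~\ref{thm:approx} there is $z\in A$ with $z\approx\ell\ell'$ at
every valuation in $\Ram(A_E)$. By Propositions~\ref{prop:product} and
\ref{prop:bijection}, $z$ is almost radical at every $v\in\Ram(A)$. Put
$a=\frac1p\Trd(z^p)$ and $K=F[T]/(T^p-a)$. Lemma~\ref{lem:radical} gives
(a), and shows in particular that $K$ is a field.

Let $w$ be a valuation of $K$ with $w(p)=0$, and let $v$ be its restriction
to $F$. If $v\in\Ram(A)$, then $K_w$ splits $A$ by (a). Otherwise $A$ is
already unramified at $v$. This proves (b).
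\end{proof}

With Albert's criterion, the theorem reduces cyclicity to a Hasse principle.

\begin{cor}\label{cor:hasse}
Suppose that for $K=F$ and for every radical extension $K/F$ of degree $p$,
no element of order $p$ in $\Br(K)$ is unramified at all the valuations of
residue characteristic different from $p$. Then every central division
$F$-algebra of degree $p$ is cyclic. \qed
\end{cor}

\begin{remark}
The hypothesis holds for the function field of a curve over $\mathbb Q_q$
with $q\neq p$, by \cite[Theorem~0.9]{Sal07}. We thus recover the
cyclicity theorem of \cite{Sal07}, without any analysis of ramification
divisors on a model.
\end{remark}

\subsection{Symbol algebras}
When roots of unity are present, the whole algebra can be approximated.
The proof replaces the product $\ell\ell'$ by a sum over the points of a
conic in the plane $\Pi$.

\begin{thm}\label{thm:symbol}
Let $A$ be a central division algebra of prime degree $p$ over a field $F$
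containing a primitive $p$-th root of unity $\zeta$. There are
$\xi,\eta\in A^\times$ such that $\xi\eta\approx\zeta\eta\xi$ at every
$v\in\Ram(A)$. Consequently there are $a,b\in F^\times$ such that
\[
A\otimes_FF_v\simeq(a,b)_\zeta\otimes_FF_v
\qquad\text{for all $v\in\Ram(A)$.}
\]
\end{thm}

\begin{proof}
For $p\leq3$ the algebra is a symbol algebra, so let $p\geq5$. We may
assume that $\Ram(A)$ is not empty. By Lemma~\ref{lem:pair}(b),
Proposition~\ref{prop:bijection} and Theorem~\ref{thm:approx}, it is enough
to find $\xi,\eta\in A_E$ with $\xi\eta\approx\zeta\eta\xi$ at every
$u\in\Ram(A_E)$.

\emph{Construction.} Since $\Gamma_E$ fixes $\zeta=xyx^{-1}y^{-1}$, it acts
on $\Pi$ by matrices $\operatorname{diag}(\theta,\theta^{-1})$, where
$\theta\colon\Gal(\Et/E)\to\Fp^\times$ is an injective character. Choose
elements $n_j\in\Et^\times x^jy^{1/j}$, for $j\in\Fp^\times$, such that
$\gamma(n_j)=n_{\theta(\gamma)j}$ for all $\gamma\in\Gal(\Et/E)$. This is
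done by making one choice in each coset of the image of $\theta$. Put
\[
m_j=n_jn_{-j}^{-1},\qquad\text{so that}\qquad m_{-j}=m_j^{-1},\quad
\gamma(m_j)=m_{\theta(\gamma)j},\quad m_j^p\in\Et.
\]
The image of $m_j$ in $\Pi=\Fp^2$ is $h_j=(2j,2/j)$. These points lie on a
nondegenerate conic, so no three of them are collinear. We have
\[
m_jm_k=\zeta^{d_{jk}}m_km_j,\qquad d_{jk}=4(j/k-k/j).
\]
For $k\neq\pm j$ let $c_{jk}$ be the integer with $|c_{jk}|<p/2$ and
$c_{jk}d_{jk}=1$ in $\Fp$. It depends only on $j/k$, and $c_{kj}=-c_{jk}$.
Put
\[
\eta_{jk}=(m_j^pm_k^p)^2\,(m_j^{-1}m_k)^{c_{jk}}.
\]
Then $\eta_{jk}=\eta_{kj}$, and
\begin{equation}\label{eq:edge}
m_j\eta_{jk}=\zeta\eta_{jk}m_j,\qquad m_k\eta_{jk}=\zeta\eta_{jk}m_k.
\end{equation}
Define
\[
\xi=\sum_jm_j,\qquad\eta=\sum_{\{j,k\}}\eta_{jk},
\]
where the second sum runs over the unordered pairs with $k\neq\pm j$. Both
elements are fixed by $\Gal(\Et/E)$, so they lie in $A_E$.

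\emph{Leading terms.} Let $u\in\Ram(A_E)$, extended to $A_{\Et}$, and put
$t_j=u(m_j)$. No three of the $t_j$ are equal. Otherwise the differences of
the three points $h_j$ would generate $\Pi$, and both $u(x)$ and $u(y)$
would lie in $u(\Et^\times)$, against \eqref{eq:notboth}.

Choose $j$ with $t_j$ minimal, and then $k\neq j$ with $t_k$ minimal. As
$t_{-l}=-t_l$ and there are at least four indices, we have $t_j<0$ and
$t_k\leq0$. In particular $k\neq-j$. Put $s_l=t_l-t_j\geq0$ for all $l$.
For every pair $\{l,l'\}$ that occurs in $\eta$,
\[
u(\eta_{ll'})-4pt_j=2p(s_l+s_{l'})+c_{ll'}(s_{l'}-s_l),
\]
and this lies between $\frac{3p}2(s_l+s_{l'})$ and
$\frac{5p}2(s_l+s_{l'})$. If $j\notin\{l,l'\}$, then $s_l+s_{l'}$ is
positive and at least $2s_k$, so
$\frac{3p}2(s_l+s_{l'})>\frac{5p}2s_k$. Therefore
\begin{equation}\label{eq:negligible}
u(\eta_{ll'})>u(\eta_{jk})\qquad\text{whenever $j\notin\{l,l'\}$.}
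\end{equation}

Suppose first that $t_k=t_j$. Then $\xi\approx m_j+m_k$ by
Lemma~\ref{lem:pair}(a). Also \eqref{eq:negligible} holds with $j$ and $k$
interchanged, so $\eta\approx\eta_{jk}$. Now \eqref{eq:edge} gives
$\xi\eta\approx\zeta\eta\xi$.

Suppose next that $t_k>t_j$, so that $\xi\approx m_j$. Let
$\eta'=\sum_{l\neq\pm j}\eta_{jl}$. The images $c_{jl}(h_l-h_j)$ of its
terms in $\Pi$ are distinct, because no three points of the conic are
collinear. Hence $u(\eta')\leq u(\eta_{jk})$ by Lemma~\ref{lem:pair}(a),
and $\eta\approx\eta'$ by \eqref{eq:negligible}. Since
$m_j\eta'=\zeta\eta'm_j$, we again get $\xi\eta\approx\zeta\eta\xi$.
\end{proof}

\begin{remark}
The algebra $A$ is cyclic if and only if $\zeta$ is a commutator
$\xi\eta\xi^{-1}\eta^{-1}$ in $A^\times$. The theorem provides one
commutator that is congruent to $\zeta$ at all the valuations in $\Ram(A)$.
The algebra $(a,b)_\zeta$ may ramify at further valuations, so it need not
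be isomorphic to $A$.
\end{remark}

\subsection{Other degrees}
We end by determining the degrees in which Theorem~\ref{thm:radical}(b)
holds. The second half of the proof uses Amitsur's algebras \cite{Amitsur}.

\begin{prop}
For an integer $n\geq2$ the following conditions are equivalent:
\begin{enumerate}
\item[(a)] $n$ is squarefree;
\item[(b)] for every field $F$ of characteristic not dividing $n$ and every
central simple $F$-algebra $B$ of degree $n$, there is $a\in F^\times$ such
that, for each field factor $K$ of $F[T]/(T^n-a)$, the algebra $B_K$ is
unramified at all the valuations $w$ of $K$ with $w(n)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose $n$ is squarefree, and write $B=\bigotimes_{p\mid n}B_p$ with $B_p$
of degree $p$. If $B_p$ is a division algebra with
$\Ram(B_p)\neq\emptyset$, let $a_p$ be given by Theorem~\ref{thm:radical}.
Otherwise put $a_p=1$. Choose integers $e_p$ with $e_p\equiv1\bmod p$ and
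$e_p\equiv0\bmod n/p$, and put $a=\prod a_p^{e_p}$. Each $K$ contains a
$p$-th root of $a_p$ for every $p\mid n$, which proves (b).

Suppose $p^2\mid n$. Let $F=\mathbb C(x_1,y_1,x_2,y_2)$, with its
lexicographic valuation $v$ of rank four. Let $B$ be the tensor product of
the symbol algebras $(x_1,y_1)$ of degree $p$ and $(x_2,y_2)$ of degree
$n/p$. Then $B_v$ is a division algebra, and
\[
v(B^\times)/v(F^\times)\simeq
(\mathbb Z/p\mathbb Z)^2\times(\mathbb Z/\tfrac np\mathbb Z)^2
\]
(see \cite{TW}). This group has exponent $n/p$.

Assume that $a$ is as in (b). The residue field is $\mathbb C$, so
unramified algebras over the finite extensions of $F_v$ are split. Thus
every field factor of $F_v[T]/(T^n-a)$ splits $B$, and has degree divisible
by $n$. So $T^n-a$ is irreducible over $F_v$ and has a root $z$ in $B_v$.
All the units of $F_v$ are $n$-th powers, so irreducibility implies that
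$v(a)$ is not divisible in $v(F^\times)$ by any prime factor of $n$. Then
$v(z)$ has order $n$ modulo $v(F^\times)$, a contradiction.
\end{proof}

\end{document}
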